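\documentclass[a4paper,11pt]{article}
\usepackage{lmodern}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Vol}{Vol}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Infinitely many conformally maximal metrics\\ on high-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
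\maketitle

\begin{abstract}
We consider the maximization of the volume-normalized $k$-th Laplace eigenvalue
in a conformal class. On the two-sphere a maximal metric exists only for $k=1$,
and the higher suprema are realized by $k$ bubbles. We prove that this picture
breaks down in every dimension $m\ge 28$. On $\Sph^m$, a maximal metric exists
for infinitely many $k$, and the optimal constant in Korevaar's inequality is not
reached at any finite $k$. On an arbitrary closed $m$-manifold, at most $m+1$
bubbles occur, however large $k$ is. These results follow from a strict binding
inequality: any $m+2$ maximizers on the sphere can be glued together with a gain.
The gluing uses an explicit conformally flat junction that has less volume, and a
larger Dirichlet-to-Neumann map, than $m+2$ disjoint Euclidean balls.
\end{abstract}
\tableofcontents

\section{Introduction and main results}

\subsection{Conformal eigenvalue optimization in high dimensions}
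Given a closed connected Riemannian manifold $(M,g)$ of dimension $m\ge2$, list the
eigenvalues of its Laplacian with multiplicity as
$0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\cdots$.
The \emph{conformal spectrum} is the sequence
\begin{equation}\label{eq:conf-spec}
  \Lambda_k([g])=\sup_{\tilde g\in[g]}\lambda_k(\tilde g)\Vol(M,\tilde g)^{2/m}.
\end{equation}
By Korevaar's inequality~\cite{Kor93}, $\Lambda_k([g])\le C([g])\,k^{2/m}$.
The basic existence problem is to decide for which $k$ the supremum is attained.
Its geometric interest comes from the fact that maximal metrics have the form
$|du|_g^2\,g$, where $u$ is an $m$-harmonic map to a sphere~\cite{KM22,Vin26}.

Such a metric may vanish at critical points of $u$. Accordingly, we say that
$\Lambda_k([g])$ is \emph{attained} if there is a sphere-valued $m$-harmonic map $u$
of class $C^{1,\gamma}$ with
\[
  \lambda_k(|du|_g^2\,g)=1
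  \qquad\text{and}\qquad
  \int_M|du|_g^m\,dv_g=\Lambda_k([g])^{m/2}.
\]
Eigenvalues of degenerate metrics are defined in Section~\ref{sec:weights}. We write
$\Lambda_k(\Sph^m)$ for the supremum in the round conformal class, and set
\[
  E_k([g])=\Lambda_k([g])^{m/2},\qquad E_k=\Lambda_k(\Sph^m)^{m/2},\qquad E_0([g])=0.
\]

The obstruction to existence is that a maximizing sequence may concentrate and split
off spheres, called \emph{bubbles}. Attaching a bubble shows that
\begin{equation}\label{eq:superadd}
  E_{k+l}([g])\ge E_k([g])+E_l\qquad(k\ge0,\ l\ge1);
\end{equation}
see Colbois and El Soufi~\cite{CES03} and \cite[Theorem~1.4]{Vin26}.
On surfaces, bubbling is the only obstruction~\cite{Pet18,KNPP22}.

For $m\ge3$, Karpukhin and Stern~\cite{KS24} and Vinokurov~\cite{Vin25} studied a
related problem in which only the mass density varies. There no bubbles form, and
maximizers exist for every $k$~\cite{Vin25}. Vinokurov~\cite{Vin26} then returned
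to~\eqref{eq:conf-spec} and proved that the supremum is always realized by a disjoint
union of maximizers on $M$ and on spheres:
\begin{equation}\label{eq:decomp}
  E_k([g])=E_{k_0}([g])+\sum_{i=1}^bE_{k_i},
  \qquad k=k_0+\dots+k_b,\quad k_0\ge0,\quad k_1,\dots,k_b\ge1.
\end{equation}
Together with a theorem of Petrides~\cite{Pet15}, this settles existence for $k=1$.

For large $k$, the decomposition~\eqref{eq:decomp} does not say whether any new
maximizer appears, and the only a priori bound on the number of bubbles is $b\le k$.
On $\Sph^2$ this bound is sharp. Karpukhin, Nadirashvili, Penskoi and
Polterovich~\cite{KNPP21} proved that $\Lambda_k(\Sph^2)=8\pi k$, and the supremum is
attained only for $k=1$. On the projective plane, too, only the first supremum is
attained~\cite{Kar21}. Our main result is that high-dimensional spheres behave
differently.

\begin{theorem}\label{thm:main}
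Let $m\ge28$. Then $\Lambda_k(\Sph^m)$ is attained for infinitely many $k$.
More precisely, every $k\ge1$ is a sum $k_1+\dots+k_b$ of at most $m+1$ positive
integers such that each $\Lambda_{k_i}(\Sph^m)$ is attained and
$E_k=E_{k_1}+\dots+E_{k_b}$.
\end{theorem}

In particular, every interval $[k/(m+1),k]$ with $k\ge1$ an integer contains an index
that admits a maximal metric. We know of no earlier example, in any dimension, of a
conformal class in which infinitely many of the suprema~\eqref{eq:conf-spec} are
attained.

The bound on the number of bubbles holds on every manifold.

\begin{theorem}\label{thm:bubbles}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\ge28$, and let
$k\ge1$. Then $b\le m+1$ in every decomposition~\eqref{eq:decomp}.
\end{theorem}

\subsection{Binding of maximizers on spheres}
The first two terms of the conformal spectrum of $\Sph^m$ are known. The round metric
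attains $\Lambda_1(\Sph^m)$~\cite{Her70,ESI86}, and Kim~\cite{Kim22} proved that
$E_2=2E_1$. Thus two maximizers cannot, in general, be glued with a gain. We show that
$m+2$ of them always can.

\begin{theorem}\label{thm:binding}
Let $m\ge28$. For all positive integers $k_1,\dots,k_{m+2}$,
\[
  E_{k_1+\dots+k_{m+2}}>E_{k_1}+\dots+E_{k_{m+2}}.
\]
\end{theorem}

\begin{corollary}\label{cor:korevaar}
Let $m\ge28$, and let $C_m$ be the least constant such that
$\Lambda_k(\Sph^m)\le C_mk^{2/m}$ for all $k\ge1$. Then
\[
  C_m=\lim_{k\to\infty}k^{-2/m}\Lambda_k(\Sph^m),
  \qquad\text{but}\qquad
  \Lambda_k(\Sph^m)<C_mk^{2/m}\quad\text{for every }k\ge1.
\]
\end{corollary}

\begin{remark}
The round metric has $\lambda_{m+2}=2(m+1)$, so an elementary comparison gives
$E_{m+2}>(m+2)E_1$ for $m\ge4$. This rules out the literal analogue of~\cite{KNPP21}.
It leaves open the possibility that some other maximizer, such as the round metric at a
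higher index, takes over the role of the basic bubble and determines $C_m$.
Corollary~\ref{cor:korevaar} excludes every such possibility.
\end{remark}

Theorem~\ref{thm:binding} rests on a statement that does not involve eigenvalues.
We denote by $B_r$ the Euclidean ball of radius $r$ centered at $0\in\R^m$, and by
$\omega_m$ the volume of $B_1$.

\begin{definition}\label{def:junction}
A \emph{junction} with $J$ ends consists of the following data:
\begin{itemize}
\item conformal diffeomorphisms $y_j\colon\Sph^m\to\R^m\cup\{\infty\}$, $1\le j\le J$,
such that the closed round balls $D_j=\{|y_j|\ge1\}$ are pairwise disjoint;
\item a conformal metric $h$ on $H=\Sph^m\setminus\bigcup_jD_j$ whose conformal factor
is measurable and bounded above and below by positive constants.
\end{itemize}
For $v\in H^1(H)$, we let $v_j$ be the harmonic function on $B_1$ with boundary values
$v\circ y_j^{-1}$.
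\end{definition}

\begin{theorem}\label{thm:junction}
For $m\ge28$, there is a junction with $J=m+2$ ends such that $\Vol(H,h)<J\omega_m$ and
\begin{equation}\label{eq:dtn}
  \int_H|dv|_h^2\,dv_h\ge\sum_{j=1}^J\int_{B_1}|\nabla v_j|^2\,dy
  \qquad\text{for all }v\in H^1(H).
\end{equation}
\end{theorem}

Inequality~\eqref{eq:dtn} says that the Dirichlet-to-Neumann form of $(H,h)$ dominates
that of $J$ disjoint unit balls.

\subsection{Ideas of the proof of existence}
The passage from a strict binding inequality to infinitely many optimizers follows the
strategy of Frank, Gontier and Lewin~\cite{FGL21} for the finite-rank Lieb--Thirring
inequality. Their binding comes from the interaction of two distant copies of an
optimizer. Because $E_2=2E_1$, we need a mechanism that involves more than two pieces.

Join two spheres by a small neck. At the scale of the neck, an eigenfunction is
approximately affine on each side. If the two affine functions are mirror images, then
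nothing flows through the neck, and the gluing produces a small loss. If they are not,
the flow through the neck costs energy, which works in favor of a large eigenvalue.
An eigenfunction can satisfy the mirror condition across one neck. It cannot satisfy all
these conditions when $m+2$ spheres are joined pairwise in the pattern of a regular
simplex, unless every affine function is constant.

To compare the resulting gain with the loss, we use a metric of Brill--Lindquist
type~\cite{BL63}, whose harmonic functions of linear growth are explicit. We bound the
energy from below by Thomson's principle, as in the classical theory of
polarization~\cite{PS51}. The final balance is the number $\Theta$ in~\eqref{eq:Theta}.
It consists of a gain of order $m$, a bounded loss from the necks, and an exponentially
small loss from their overlaps.

The junction uses nothing about the maximizers except that their conformal factors are
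continuous. In particular, no information on multiplicities or spectral gaps is needed.

\subsection{Discussion and open questions}
The threshold $28$ is what our estimates give, and we do not claim that it is optimal.
The dimension enters only through Theorem~\ref{thm:junction}. A junction with the same
two properties in a dimension $m\ge3$, with any number of ends, would give infinitely
many maximizers on that sphere. The proof also does not identify the indices $k$, and it
does not exclude that on another manifold most of the volume goes into bubbles.

\begin{question}
For which $3\le m\le27$ is $\Lambda_k(\Sph^m)$ attained for infinitely many $k$?
Does $E_k=kE_1$ hold for all $k$ when $m=3$?
\end{question}

\begin{question}
For large $m$, is $\Lambda_k(\Sph^m)$ attained for all sufficiently large $k$?
\end{question}

There is a parallel problem in which one minimizes eigenvalues of the conformal
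Laplacian. For that problem, Humbert, Petrides and Premoselli~\cite{HPP26} recently gave
a criterion for the existence of extremal metrics at infinitely many indices, and noted
that no example is known. Our results do not apply to it.

\section{Preliminaries}
From now on $m\ge3$, and we abbreviate
\[
  \omega=\omega_m,\qquad q=\frac m{m-2},\qquad p=2q.
\]
The letter $C$ denotes a positive constant whose value may change from line to line.

\subsection{Eigenvalues of metrics and measures}\label{sec:weights}
Let $G=\rho^2g$, where $\rho\ge0$ is bounded, measurable and not almost everywhere zero.
Let $\mu\ne0$ be a nonnegative measure with bounded density. We put
\[
  \En_G(v)=\int|dv|_g^2\,\rho^{m-2}\,dv_g,\qquad dv_G=\rho^m\,dv_g,\qquad
  Q_{G,\mu}(v)=\En_G(v)-\int v^2\,d\mu.
\]
Following~\cite{Vin26}, define
\[
  \lambda_k(G,\mu)=\inf_F\ \sup_{v\in F\setminus\{0\}}\frac{\En_G(v)}{\int v^2\,d\mu},
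  \qquad \lambda_k(G)=\lambda_k(G,dv_G),
\]
where $F$ runs over the $(k+1)$-dimensional subspaces of $C^\infty(M)$ that inject into
$L^2(\mu)$.

The \emph{index} $\ind Q$ of a quadratic form is the supremum of the dimensions of the
subspaces on which it is negative definite. Thus
\begin{equation}\label{eq:index}
  \lambda_k(G,\mu)\ge1\iff\ind Q_{G,\mu}\le k.
\end{equation}
Since $Q_{G,\mu}$ is continuous on $H^1(M)$, its index is the same on $C^\infty(M)$ and
on $H^1(M)$.

\begin{lemma}\label{lem:index}
Let $Q,Q_1,\dots,Q_J$ be quadratic forms and $T_1,\dots,T_J$ linear maps such that
$Q(v)\ge\sum_jQ_j(T_jv)$ for all $v$. Then $\ind Q\le\sum_j\ind Q_j$.
\end{lemma}
\begin{proof}
We may assume that the right-hand side is finite. Each $Q_j$ is nonnegative on the
$Q_j$-orthogonal complement of a maximal negative definite subspace. Hence $Q$ is
nonnegative on a subspace of codimension at most $\sum_j\ind Q_j$.
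\end{proof}

\subsection{Existence up to bubbling}
The following theorem of Vinokurov is the only external input in the proofs of
Theorems~\ref{thm:main}, \ref{thm:bubbles} and~\ref{thm:binding}.

\begin{theorem}[{\cite[Theorems~1.1 and~1.4, Remark~1.5]{Vin26}}]\label{thm:vin}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\ge3$, possibly the
round sphere, and let $k\ge1$.
\begin{enumerate}
\item[(a)] For all $G$ and $\mu$ as above,
$\lambda_k(G,\mu)\,\mu(M)\le\Lambda_k([g])\Vol(M,G)^{(m-2)/m}$.
\item[(b)] The inequalities~\eqref{eq:superadd} hold.
\item[(c)] There is a decomposition~\eqref{eq:decomp} in which $\Lambda_{k_i}(\Sph^m)$ is
attained for each $i\ge1$, and $\Lambda_{k_0}([g])$ is attained if $k_0\ge1$.
\end{enumerate}
\end{theorem}

Part (a) says that decoupling the measure from the metric does not increase the supremum.
Combine it with~\eqref{eq:index} and the inequality $t^{m/2}\ge1+\frac m2(t-1)$ for
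$t=\mu(M)/\Vol(M,G)$. This gives
\begin{equation}\label{eq:linearized}
  \ind Q_{G,\mu}\le k\quad\Longrightarrow\quad
  E_k([g])\ge\frac m2\,\mu(M)-\frac{m-2}2\,\Vol(M,G).
\end{equation}

\subsection{Reduction to linear boundary data}
For a junction, $\En_h$ denotes the Dirichlet energy on $H$. The next lemma shows that in
Theorem~\ref{thm:junction} it suffices to control the linear parts of the functions $v_j$.

\begin{lemma}\label{lem:collar}
Suppose that a junction with $J$ ends satisfies $\Vol(H,h)<J\omega$ and
\begin{equation}\label{eq:weak}
  \En_h(v)\ge\omega\sum_j|\nabla v_j(0)|^2\qquad\text{for all }v\in H^1(H).
\end{equation}
Then there is a junction with $J$ ends and volume less than $J\omega$ that
satisfies~\eqref{eq:dtn}.
\end{lemma}
\begin{proof}
Write $\Vol(H,h)=J\omega-\eta$. For $R>2$, extend $h$ to
$H^R=\{|y_j|<R\text{ for all }j\}$ by the flat metric $|dy_j|^2$ on each collar
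$\{1\le|y_j|<R\}$. Then $\Vol(H^R,h)=J\omega R^m-\eta$.

Let $v\in H^1(H^R)$, and let $\hat v_j$ be the harmonic function on $B_R$ that agrees
with $v$ on $\{|y_j|=R\}$. We claim that, in the chart $y_j$,
\begin{equation}\label{eq:collar}
  \int_{B_R\setminus B_1}|\nabla v|^2+\omega|\nabla v_j(0)|^2
  \ge(1-2R^{-m-2})\int_{B_R}|\nabla\hat v_j|^2.
\end{equation}
Both sides split over spherical harmonics, so we treat each degree $n$ separately.

For $n=0$, the right-hand side vanishes. For $n=1$, extend the component to $B_1$ by the
linear function $\nabla v_j(0)\cdot y$ and apply the Dirichlet principle. For $n\ge2$,
the least energy on the collar with given values on $\partial B_R$ is achieved by the
radial profile $r^n+\frac n{n+m-2}r^{2-m-n}$, whose derivative vanishes at $r=1$. The
ratio of this energy to that of the harmonic extension to $B_R$ is
\[
  \frac{1-R^{-(2n+m-2)}}{1+\frac n{n+m-2}R^{-(2n+m-2)}}\ge1-2R^{-m-2}.
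\]
This proves~\eqref{eq:collar}.

By~\eqref{eq:weak} and~\eqref{eq:collar}, the metric
$h'=(1-2R^{-m-2})^{-2/(m-2)}h$ on $H^R$ satisfies
$\En_{h'}(v)\ge\sum_j\int_{B_R}|\nabla\hat v_j|^2$. Its volume is
\[
  (1-2R^{-m-2})^{-q}(J\omega R^m-\eta)=J\omega R^m-\eta+O(R^{-2}).
\]
For large $R$, the metric $R^{-2}h'$ and the charts $y_j/R$ give the required junction.
\end{proof}

\section{Construction of a junction in \texorpdfstring{$\Sph^m$}{the sphere}}
In this section $m\ge28$, $J=m+2$ and $N=m+1$. Constants depend only on $m$.

\subsection{The Brill--Lindquist metric of a regular simplex}
Let $x_1,\dots,x_J\in\Sph^m\subset\R^{m+1}$ be the vertices of a regular simplex, with
edge length $L$. Set
\[
  g_*=L^{-2}g_{\Sph^m},\qquad t_j(x)=L^{-2}|x-x_j|^2,\qquad
  \phi_j=t_j^{-(m-2)/2},\qquad \phi=\sum_j\phi_j.
\]
On $\Sph^m\setminus\{x_1,\dots,x_J\}$ we consider the metric $h=\phi^{4/(m-2)}g_*$.

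The inversion $x\mapsto L(x-x_j)/|x-x_j|^2$ maps $\Sph^m\setminus\{x_j\}$ onto a
hyperplane, which we identify with $\R^m$. Denote this chart by $y=y_j$, and let $z_l$ be
the image of $x_l$ for $l\ne j$. The dependence of $z_l$ on $j$ is suppressed. The
distance formula for inversions gives
\[
  |dy|^2=\phi_j^{4/(m-2)}g_*,\qquad |y-z_l|^2=t_l/t_j.
\]
Hence the $N$ points $z_l$ form a regular simplex with unit edges. We place the origin at
its center, so that
\begin{equation}\label{eq:simplex}
  \sum_{l\ne j}z_l=0,\qquad \sum_{l\ne j}z_l\otimes z_l=\tfrac12 I,\qquad
  |z_l|^2=\frac m{2N}.
\end{equation}

In this chart $h=\Phi^{4/(m-2)}|dy|^2$, where
\begin{equation}\label{eq:Phi}
  \Phi=\frac\phi{\phi_j}=1+\sum_{l\ne j}|y-z_l|^{2-m}=1+N|y|^{2-m}+O(|y|^{-m-1})
  \quad\text{as }y\to\infty.
\end{equation}
The terms of order $|y|^{1-m}$ and $|y|^{-m}$ vanish by~\eqref{eq:simplex} and the
harmonicity of $|y|^{2-m}$. Here and below, asymptotic expansions in $y$ may be
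differentiated term by term. The energy density of $h$ is $\Phi^2|\nabla v|^2dy$, and its
volume form is $\Phi^p\,dy$.

For large $r$, the round balls $\{|y_j|\ge r\}$ are disjoint. We set
\[
  H_r=\{|y_j|<r\text{ for all }j\},\qquad
  \kappa(r)=1+mNr^{2-m}-\frac{m(3m-2)}2\,r^{-m}.
\]

\subsection{Harmonic functions of linear growth}
For $a=(a_1,\dots,a_J)\in(\R^m)^J$, write $|a|^2=\sum_j|a_j|^2$.

\begin{lemma}\label{lem:harmonic}
For every $a$ there are an $h$-harmonic function $w$ on
$\Sph^m\setminus\{x_1,\dots,x_J\}$, numbers $c_j$ and vectors $b_j\in\R^m$, all depending
linearly on $a$, such that in each chart $y=y_j$,
\begin{equation}\label{eq:w}
  w=c_j+(1-N|y|^{2-m})\,a_j\cdot y+|y|^{-m}\,b_j\cdot y+O(|a||y|^{-m})
  \quad\text{as }y\to\infty.
\end{equation}
Moreover,
\begin{equation}\label{eq:ab}
  \sum_ja_j\cdot b_j\le\frac{3m-2}2\,|a|^2.
\end{equation}
\end{lemma}
\begin{proof}
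For $l\ne j$, put $\alpha_{jl}=-a_j\cdot z_l$, computed in the chart $y_j$.
By~\eqref{eq:simplex},
\[
  \sum_{l\ne j}\alpha_{jl}=0,\qquad a_j=-2\sum_{l\ne j}\alpha_{jl}z_l,\qquad
  |a_j|^2=2\sum_{l\ne j}\alpha_{jl}^2.
\]
Let $\beta_l=\sum_{j\ne l}\alpha_{jl}$ be the column sums, so that $\sum_l\beta_l=0$.
Define the diagonal entries by $\alpha_{jj}=c_j=-\beta_j/J$. The function
$\ell_j=\sum_{l=1}^J\alpha_{jl}t_l/t_j$ equals $c_j+a_j\cdot y$ in the chart $y_j$.
We set
\[
  w=\sum_j\frac{\phi_j}{\phi}\,\ell_j.
\]
In the chart $y_j$, the $j$-th summand is the quotient $\ell_j/\Phi$ of two Euclidean
harmonic functions. Thus $\operatorname{div}(\Phi^2\nabla(\ell_j/\Phi))=0$, and $w$ is
$h$-harmonic.

Fix $j$. In the chart $y_j$,
\[
  \Phi w=c_j+a_j\cdot y+\sum_{l\ne j}|y-z_l|^{-m}
  \Bigl(\alpha_{lj}+\sum_{n\ne j}\alpha_{ln}|y-z_n|^2\Bigr).
\]
We have $\sum_{n\ne j}\alpha_{ln}=c_l-\alpha_{lj}$ and
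$\sum_{l\ne j}(c_l-\alpha_{lj})=-c_j-\beta_j=Nc_j$. Using
$|y-z_l|^{-m}=|y|^{-m}(1+m|y|^{-2}y\cdot z_l+O(|y|^{-2}))$, we obtain
\[
  \Phi w=c_j(1+N|y|^{2-m})+a_j\cdot y+|y|^{-m}b_j\cdot y+O(|a||y|^{-m}),
\]
where
\[
  b_j=\sum_{l\ne j}\Bigl(m(c_l-\alpha_{lj})z_l-2\sum_{n\ne j}\alpha_{ln}z_n\Bigr).
\]
Division by~\eqref{eq:Phi} gives~\eqref{eq:w}.

To prove~\eqref{eq:ab}, let $\langle\cdot,\cdot\rangle$ be the Euclidean inner product on
the \emph{off-diagonal} entries of $J\times J$ matrices. Then $\|\alpha\|^2=\frac12|a|^2$.
Since $a_j\cdot z_l=-\alpha_{jl}$, and
$\sum_{l\ne j}\alpha_{ln}=\beta_n+c_n-\alpha_{jn}$ for $n\ne j$, we get
\begin{align*}
  \sum_ja_j\cdot b_j
  &=-m\sum_lc_l\beta_l+m\langle\alpha,\alpha^T\rangle
    +2\sum_n\beta_n(\beta_n+c_n)-2\|\alpha\|^2\\
  &=\frac{3m+2}{m+2}\,|\beta|^2+m\langle\alpha,\alpha^T\rangle-2\|\alpha\|^2.
\end{align*}
Split the off-diagonal part of $\alpha$ as $\alpha'+\alpha''$, where
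\[
  \alpha'_{jl}=\xi_l+\frac{\xi_j}N,\qquad \xi=\frac N{N^2-1}\,\beta.
\]
The matrix $\alpha'$ has zero row sums and has column sums $\beta_l$. So $\alpha''$ has
zero row and column sums, and is therefore orthogonal to both $\alpha'$ and
$\alpha'^T$. Furthermore,
\[
  \|\alpha'\|^2=\xi\cdot\beta=\frac{m+1}{m(m+2)}\,|\beta|^2,\qquad
  \langle\alpha',\alpha'^T\rangle=\frac{\xi\cdot\beta}N=\frac{\|\alpha'\|^2}{m+1}.
\]
It follows that
\[
  \sum_ja_j\cdot b_j
  =(3m-2)\|\alpha'\|^2+m\langle\alpha'',\alpha''^T\rangle-2\|\alpha''\|^2
  \le(3m-2)\|\alpha\|^2.\qedhere
\]
\end{proof}

\subsection{A lower bound for the energy}
For $v\in H^1(H_r)$, let
\[
  a_j(v)=\frac1{\omega r^m}\int_{|y_j|=r}v\,\nu\,dS,\qquad \nu=\frac y{|y|}.
\]
This is the gradient at the origin of the harmonic function on $B_r$ with the same
boundary values as $v$ on $\{|y_j|=r\}$.

\begin{proposition}\label{prop:energy}
For all large $r$ and all $v\in H^1(H_r)$,
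\[
  \int_{H_r}|dv|_h^2\,dv_h\ge\omega r^m\bigl(\kappa(r)-Cr^{-m-1}\bigr)|a(v)|^2.
\]
\end{proposition}
\begin{proof}
Write $\En$ for the Dirichlet form of $h$ on $H_r$. Let $w$ be given by
Lemma~\ref{lem:harmonic} with $a=a(v)$. By~\eqref{eq:Phi} and~\eqref{eq:w}, on the sphere
$\{|y_j|=r\}$ we have
\[
  \Phi^2\partial_rw=A_j\cdot\nu+e_j,\qquad
  A_j=\bigl(1+(m-1)Nr^{2-m}\bigr)a_j-(m-1)r^{-m}b_j,
\]
with $|e_j|\le C|a|r^{-m-1}$. The total flux $\int_{|y_j|=r}\Phi^2\partial_rw\,dS$ is
independent of $r$, since $w$ is harmonic. It is also $O(r^{-2})$, so it vanishes.
Hence $e_j$ has mean zero.

Let $\bar v_j$ be the mean of $v$ on $\{|y_j|=r\}$. The trace and Poincar\'e inequalities
on the annulus $\{r/2<|y_j|<r\}$, where $\Phi\ge1$, give
$\int_{|y_j|=r}(v-\bar v_j)^2\,dS\le Cr\En(v)$. Therefore
\[
  \Bigl|\int_{|y_j|=r}v\,e_j\,dS\Bigr|\le C|a|r^{-m/2-1}\En(v)^{1/2}
  \le Cr^{-1}|a|^2+Cr^{-m-1}\En(v).
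\]
Green's formula now yields
\begin{align*}
  \En(v,w)&\ge\omega r^m\sum_jA_j\cdot a_j-Cr^{-1}|a|^2-Cr^{-m-1}\En(v),\\
  \En(w)&=\omega r^m\sum_jA_j\cdot\bigl((1-Nr^{2-m})a_j+r^{-m}b_j\bigr)+O(r^{-1}|a|^2).
\end{align*}
Since $\En(v)\ge2\En(v,w)-\En(w)$, we conclude that
\begin{align*}
  (1+Cr^{-m-1})\En(v)
  &\ge\omega r^m\sum_jA_j\cdot\bigl((1+Nr^{2-m})a_j-r^{-m}b_j\bigr)-Cr^{-1}|a|^2\\
  &\ge\omega r^m\Bigl((1+mNr^{2-m})|a|^2-mr^{-m}\sum_ja_j\cdot b_j\Bigr)-Cr^{-1}|a|^2.
\end{align*}
It remains to apply~\eqref{eq:ab}.
\end{proof}

\subsection{An upper bound for the volume}
Set $\tau=p-2\in(0,1)$. For distinct $j,l,n$, define
\begin{equation}\label{eq:T}
  T=\frac2\omega\int_{\Sph^m}\phi_j\phi_l
  \bigl[(\phi_j+\phi_l+\phi_n)^\tau-(\phi_j+\phi_l)^\tau\bigr]\,dv_{g_*}.
\end{equation}
By symmetry, $T$ does not depend on the indices. We also put
\begin{equation}\label{eq:Theta}
  \Xi=\frac m{m-4}\binom p2+\frac m{2m-6}\binom p3,\qquad
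  \Theta=qm-N(\Xi-1)-\binom N2T.
\end{equation}

\begin{lemma}\label{lem:Theta}
For $m\ge28$, the number $T$ is finite and $\Theta>0$.
\end{lemma}
\begin{proof}
We compute~\eqref{eq:T} in the chart $y_n$. Let $r_1=|y-z_j|$, $r_2=|y-z_l|$ and
$s_i=r_i^{2-m}$. Then
\[
  T=\frac2\omega\int_{\R^m}s_1s_2\bigl[(1+s_1+s_2)^\tau-(s_1+s_2)^\tau\bigr]\,dy.
\]
Let $\varrho$ be the distance from $y$ to the line through $z_j$ and $z_l$. On functions
of $(r_1,r_2)$, Lebesgue measure takes the form
$(m-1)\omega_{m-1}\varrho^{m-3}r_1r_2\,dr_1dr_2$.

The number $\varrho$ is twice the area of a triangle with sides $1,r_1,r_2$. Thus
$\varrho^3$ equals $(r_1r_2)^2$ times the product of the sines of its angles, and so
$\varrho\le\frac{\sqrt3}2(r_1r_2)^{2/3}$. With
\[
  \theta=1-\frac p3=\frac{m-6}{3(m-2)},
\]
the change of variables $r_i\mapsto s_i$ gives
\[
  T\le\frac{2(m-1)}{(m-2)^2}\,\frac{\omega_{m-1}}{\omega_m}
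  \Bigl(\frac34\Bigr)^{\frac{m-3}2}\,\mathcal I,
\]
where
\[
  \mathcal I=\int_0^\infty\!\!\int_0^\infty(s_1s_2)^{\theta-1}
  \bigl[(1+s_1+s_2)^\tau-(s_1+s_2)^\tau\bigr]\,ds_1ds_2.
\]
The bracket equals $\tau\int_0^1(t+s_1+s_2)^{-3\theta}\,dt$. By Dirichlet's integral,
\[
  \mathcal I=\tau\,\frac{\Gamma(\theta)^3}{\Gamma(3\theta)}\int_0^1t^{-\theta}\,dt
  =\frac6m\,\frac{\Gamma(\theta)^3}{\Gamma(3\theta)}.
\]
The logarithmic convexity of $\Gamma$ implies
\[
  \frac{\Gamma(\theta)^3}{\Gamma(3\theta)}
  =\frac3{\theta^2}\,\frac{\Gamma(1+\theta)^3}{\Gamma(1+3\theta)}\le\frac3{\theta^2},
  \qquad
  \frac{\omega_{m-1}}{\omega_m}
  =\frac{\Gamma(\frac m2+1)}{\sqrt\pi\,\Gamma(\frac{m+1}2)}\le\sqrt{\frac{m+1}{2\pi}}.
\]
Consequently,
\[
  \binom N2T\le\frac{162\,(m^2-1)}{(m-6)^2}\sqrt{\frac{m+1}{2\pi}}
  \Bigl(\frac34\Bigr)^{\frac{m-3}2}.
\]
The right-hand side decreases for $m\ge28$. At $m=28$ it is less than
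$262.1\cdot2.149\cdot0.02744<15.5$.

The number $\Xi$ also decreases in $m$. At $m=28$ it equals
\[
  \frac{210}{169}\Bigl(\frac76+\frac{28}{975}\Bigr)<1.49.
\]
Finally, $qm=m^2/(m-2)>m+2$. Hence, for $m\ge28$,
\[
  \Theta>m+2-0.49(m+1)-15.5=0.51\,m-13.99>0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:volume}
As $r\to\infty$,
\[
  \Vol(H_r,h)\le J\omega\bigl(r^m\kappa(r)^q-\Theta+o(1)\bigr).
\]
\end{proposition}
\begin{proof}
The function $t\mapsto t^\tau$ is concave, so for positive numbers $A,s_1,s_2,\dots$ we have
\[
  \Bigl(A+\sum_ns_n\Bigr)^\tau\le A^\tau+\sum_n\bigl[(A+s_n)^\tau-A^\tau\bigr].
\]
Expand $\phi^p=\sum_j\phi_j^2\phi^\tau+2\sum_{j<l}\phi_j\phi_l\phi^\tau$. Apply the
inequality with $A=\phi_j$ in the first sum and with $A=\phi_j+\phi_l$ in the second.
This gives
\begin{align*}
  \phi^p\le{}&\sum_j\phi_j^p+\sum_{j<l}\bigl[(\phi_j+\phi_l)^p-\phi_j^p-\phi_l^p\bigr]\\
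  &+2\sum_{j<l}\ \sum_{n\ne j,l}\phi_j\phi_l
  \bigl[(\phi_j+\phi_l+\phi_n)^\tau-(\phi_j+\phi_l)^\tau\bigr].
\end{align*}
All summands are nonnegative. We integrate over $H_r$ with respect to $dv_{g_*}$.
The first sum contributes at most $J\omega r^m$, and the last at most
$J\omega\binom N2T$.

In the middle sum, split each integral into the regions $\phi_l<\phi_j$ and
$\phi_j<\phi_l$. This produces $JN$ integrals. In the appropriate chart, each is at most
\[
  I_r=\int_{B_r\cap\{|y-z_l|>1\}}\bigl[(1+s)^p-1-s^p\bigr]\,dy,
  \qquad s=|y-z_l|^{2-m}.
\]
Since $2<p<3$, Taylor's formula gives $(1+s)^p-1\le ps+\binom p2s^2+\binom p3s^3$.
The integrals of $s^2$, $s^3$ and $s^p$ over $\{|y-z_l|>1\}$ are
$\frac m{m-4}\omega$, $\frac m{2m-6}\omega$ and $\omega$, respectively. By the formula
for the Newtonian potential of a ball,
\[
  \int_{B_r\cap\{|y-z_l|>1\}}s\,dy
  =\omega\Bigl(\frac m2r^2-\frac{m-2}2|z_l|^2-\frac m2\Bigr).
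\]
Using $|z_l|^2=m/(2N)$, we obtain
\[
  I_r\le\omega\Bigl(qmr^2-\frac{m^2}{2N}-qm+\Xi-1+o(1)\Bigr).
\]
Note that $\frac{m^2}2+Nqm=q\frac{m(3m-2)}2+qm$. Adding the three contributions, we find
\[
  \frac{\Vol(H_r,h)}{J\omega}\le r^m+q\Bigl(mNr^2-\frac{m(3m-2)}2\Bigr)-\Theta+o(1).
\]
Since $m>4$, the right-hand side equals $r^m\kappa(r)^q-\Theta+o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:junction}}
Let $\kappa'=\kappa(r)-Cr^{-m-1}$, with $C$ as in Proposition~\ref{prop:energy}.
Consider the junction formed by $H_r$, the charts $y_j/r$ and the metric
\[
  h'=r^{-2}(\kappa')^{-2/(m-2)}h.
\]
For this junction $\nabla v_j(0)=ra_j(v)$, so Proposition~\ref{prop:energy} is exactly
inequality~\eqref{eq:weak}. By Proposition~\ref{prop:volume},
\[
  \Vol(H_r,h')=r^{-m}(\kappa')^{-q}\Vol(H_r,h)
  \le J\omega\bigl(1-\Theta r^{-m}+o(r^{-m})\bigr).
\]
By Lemma~\ref{lem:Theta}, this is less than $J\omega$ for large $r$.
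Lemma~\ref{lem:collar} completes the proof.\qed

\section{Proof of the binding inequality and existence}

\subsection{Gluing maximizers along a junction}
\begin{proposition}\label{prop:glue}
Let $m\ge3$. Suppose that there is a junction with $J$ ends that satisfies
$\Vol(H,h)<J\omega$ and~\eqref{eq:dtn}. If $k_1,\dots,k_J\ge1$ and each
$\Lambda_{k_j}(\Sph^m)$ is attained, then
\[
  E_{k_1+\dots+k_J}>E_{k_1}+\dots+E_{k_J}.
\]
\end{proposition}
\begin{proof}
Write $\Vol(H,h)=J\omega-\eta$ with $\eta>0$, and put $E=\sum_jE_{k_j}$. We use two small
parameters, first choosing $\delta\in(0,\frac12)$ and then $\epsilon$. Constants depend
only on the junction.

The $j$-th maximizer has a continuous conformal factor that is not identically zero.
Choose a stereographic coordinate centered at a point where this factor is positive, and
rescale it. The maximizer then reads $\rho_j(y)^2|dy|^2$ with $\rho_j(0)=1$. For small
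$\epsilon$, both $\rho_j^{m-2}$ and $\rho_j^m$ lie in $[1-\delta,1+\delta]$ on
$B_\epsilon$. Define
\[
  G_j=y_j^*\bigl(\epsilon^2\rho_j(\epsilon y)^2|dy|^2\bigr),
  \qquad Q_j=Q_{G_j,\,dv_{G_j}}.
\]
The metric $G_j$ is the pullback of the maximizer by a conformal diffeomorphism of
$\Sph^m$. Hence $\Vol(\Sph^m,G_j)=E_{k_j}$ and, by~\eqref{eq:index}, $\ind Q_j\le k_j$.

Define a conformal metric $G$ and a measure $\mu$ on $\Sph^m$ as follows. On $D_j$, let
$G=G_j$ and $\mu=dv_{G_j}$. On $H$, let
\[
  G=(1+\delta)^{4/(m-2)}\epsilon^2h,\qquad
  \mu=(1-\delta)^2J\omega\epsilon^m\,\frac{dv_h}{\Vol(H,h)}.
\]
Both have bounded densities with respect to the round metric.

\paragraph{The index.}
For $v\in C^\infty(\Sph^m)$, let $T_jv\in H^1(\Sph^m)$ be equal to $v$ on $D_j$ and to
$v_j\circ y_j$ on $\Sph^m\setminus D_j$. By~\eqref{eq:dtn} and the mean value property
of $v_j$,
\begin{align}
  \sum_j\int_{\Sph^m\setminus D_j}|dT_jv|_{G_j}^2\,dv_{G_j}
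  &\le(1+\delta)\epsilon^{m-2}\En_h(v),\label{eq:glue1}\\
  \sum_j\int_{\Sph^m\setminus D_j}(T_jv)^2\,dv_{G_j}
  &\ge(1-\delta)\omega\epsilon^m\sum_jv_j(0)^2.\label{eq:glue2}
\end{align}
Let $\bar v$ be the mean of $v$ on $(H,h)$. The domain $H$ is smooth and connected, and
$v_j(0)$ is a boundary average of $v$. The Poincar\'e and trace inequalities give
\[
  \int_H(v-\bar v)^2\,dv_h+\sum_j|v_j(0)-\bar v|^2\le C\En_h(v).
\]
Since $\bar v^2\le(1-\delta)^{-1}v_j(0)^2+\delta^{-1}|v_j(0)-\bar v|^2$ for each $j$,
it follows that
\begin{equation}\label{eq:glue3}
  \int_Hv^2\,d\mu\le(1-\delta)\omega\epsilon^m\sum_jv_j(0)^2
  +C\delta^{-1}\epsilon^m\En_h(v).
\end{equation}
In the difference $Q_{G,\mu}(v)-\sum_jQ_j(T_jv)$, the integrals over the balls $D_j$
cancel. Thus \eqref{eq:glue1}--\eqref{eq:glue3} imply
\[
  Q_{G,\mu}(v)-\sum_jQ_j(T_jv)
  \ge\bigl((1+\delta)^2-(1+\delta)-C\delta^{-1}\epsilon^2\bigr)\epsilon^{m-2}\En_h(v).
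\]
The right-hand side is nonnegative when $\epsilon$ is small in terms of $\delta$.
By Lemma~\ref{lem:index}, $\ind Q_{G,\mu}\le k_1+\dots+k_J$.

\paragraph{The mass and the volume.}
The $G_j$-volume of $\Sph^m\setminus D_j$ lies between $(1-\delta)\omega\epsilon^m$ and
$(1+\delta)\omega\epsilon^m$. Therefore
\begin{align*}
  \mu(\Sph^m)&\ge E-(1+\delta)J\omega\epsilon^m+(1-\delta)^2J\omega\epsilon^m
  \ge E-C\delta\epsilon^m,\\
  \Vol(\Sph^m,G)&\le E-(1-\delta)J\omega\epsilon^m+(1+\delta)^p(J\omega-\eta)\epsilon^m
  \le E-(\eta-C\delta)\epsilon^m.
\end{align*}
Now~\eqref{eq:linearized} gives
\[
  E_{k_1+\dots+k_J}\ge E+\Bigl(\frac{m-2}2\,\eta-C\delta\Bigr)\epsilon^m,
\]
which exceeds $E$ if $\delta$ was chosen small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:binding}}
Apply Theorem~\ref{thm:vin}(c) on $\Sph^m$ to each $k_j$. This gives positive integers
$l_1,\dots,l_b$, with $b\ge m+2$, such that every $\Lambda_{l_i}(\Sph^m)$ is attained and
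\[
  \sum_il_i=\sum_jk_j,\qquad \sum_iE_{l_i}=\sum_jE_{k_j}.
\]
By Theorem~\ref{thm:junction} and Proposition~\ref{prop:glue},
$E_{l_1+\dots+l_{m+2}}>E_{l_1}+\dots+E_{l_{m+2}}$. Adding the remaining terms by means
of~\eqref{eq:superadd} proves the theorem.\qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:bubbles}}
Theorem~\ref{thm:binding} and~\eqref{eq:superadd} show that
\begin{equation}\label{eq:strict}
  E_{k_1+\dots+k_b}>E_{k_1}+\dots+E_{k_b}
  \qquad\text{whenever }b\ge m+2\text{ and all }k_i\ge1.
\end{equation}
By Theorem~\ref{thm:vin}(c), each $k\ge1$ is a sum $k_1+\dots+k_b$ of indices for which
the supremum on $\Sph^m$ is attained, with $E_k=\sum_iE_{k_i}$. Then~\eqref{eq:strict}
forces $b\le m+1$. The largest $k_i$ is at least $k/(m+1)$, so there are infinitely many
such indices. This proves Theorem~\ref{thm:main}.

If a decomposition~\eqref{eq:decomp} on $(M,g)$ had $b\ge m+2$, then~\eqref{eq:strict}
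and~\eqref{eq:superadd} would give
\[
  E_k([g])<E_{k_0}([g])+E_{k-k_0}\le E_k([g]),
\]
which is absurd. This proves Theorem~\ref{thm:bubbles}.\qed

\subsection{Proof of Corollary~\ref{cor:korevaar}}
The sequence $E_k$ is superadditive by~\eqref{eq:superadd}, and $E_k/k$ is bounded by
Korevaar's inequality. Fekete's lemma gives
$\lim_kE_k/k=\sup_kE_k/k=C_m^{m/2}$. For every $k\ge1$, Theorem~\ref{thm:binding} yields
\[
  \frac{E_k}k<\frac{E_{(m+2)k}}{(m+2)k}\le C_m^{m/2}.
\]
This proves the corollary.\qed

\end{document}
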